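\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{introcoro}[introtheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\term}[1]{{\bf #1}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\hM}{\widehat M}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\Spin}{\mathrm{Spin}}

\title{Eight almost equivalence classes of transitive Anosov flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify transitive Anosov flows on all closed 3-manifolds, orientable or not, up to surgery along closed orbits. There are eight classes. Six of them live on non-orientable manifolds, where a bordism invariant is needed to tell them apart. More generally, flows with a free action of a finite group are classified, up to equivariant surgery along free orbits, by a twisted spin bordism group.
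\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main statement}

Two Anosov flows on closed connected 3-manifolds are \term{almost equivalent} if they become orbit equivalent once finitely many closed orbits are removed from each. The orientation characters of the unstable and stable bundles $E^u,E^s$ give a homomorphism $\pi_1(M)\to\{\pm1\}^2$. Its image, the \term{type} of the flow, is invariant under almost equivalence.

On a non-orientable manifold, the splitting $TM=\RR\oplus E^u\oplus E^s$ yields a further invariant in~$\ZZ/2$. If exactly one of $E^u,E^s$ is non-orientable, the zero set of a generic section of that bundle is a stably framed surface, and we take its \term{Arf invariant}. If both are non-orientable, the zero set of a generic section of $E^u\oplus E^s$ is a stably framed curve, and we call its class in $\pi_1^{\rm st}=\ZZ/2$ the \term{parity} of the flow.

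\begin{introtheorem}\label{T:A}
Transitive Anosov flows on closed connected 3-manifolds form exactly eight almost equivalence classes, distributed as follows.
\begin{center}\upshape
\begin{tabular}{|c|c|c|c|}
\hline
Manifold & Orientable bundles & Classes & Complete invariant\\ \hline
orientable & $E^u$ and $E^s$ & 1 & \\ \hline
orientable & neither & 1 & \\ \hline
non-orientable & $E^u$ only & 2 & Arf invariant\\ \hline
non-orientable & $E^s$ only & 2 & Arf invariant\\ \hline
non-orientable & neither & 2 & parity\\ \hline
\end{tabular}
\end{center}
\end{introtheorem}

We deduce this from an equivariant statement. Fix a finite group $G$ and a homomorphism $w=(w^u,w^s):G\to\{\pm1\}^2$. A \term{$(G,w)$-flow} is a transitive Anosov flow on a closed connected 3-manifold $\hM$, with a free action of $G$ commuting with the flow, and with orientations of $E^u,E^s$ on which $G$ acts through~$w$. We write $M=\hM/G$, and call a closed curve in $M$ \term{free} if its lifts to $\hM$ are closed.

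We write $\varphi\sim\varphi'$ if there is an equivariant almost equivalence which respects the orientations of $E^u,E^s$ and preserves the meridian of every removed orbit that is not free. Thus surgery takes place along free orbits only.

The characters $w^u,w^s$ define line bundles $L^u,L^s$ over $BG$. Let $\Omega(G,w)$ be the bordism group of closed 3-manifolds $M\to BG$ with a spin structure on $TM-L^u-L^s$. The Anosov splitting gives every $(G,w)$-flow $\varphi$ a class $[\varphi]\in\Omega(G,w)$.

\begin{introtheorem}\label{T:B}
The map $\varphi\mapsto[\varphi]$ induces a bijection from the set of $(G,w)$-flows modulo $\sim$ onto $\Omega(G,w)$.
\end{introtheorem}

\subsection{Motivation and corollaries}

Goodman~\cite{Go} and Fried~\cite{Fr} showed how to perform surgery on a closed orbit of an Anosov flow. The problem of deciding which transitive flows are related by such surgeries goes back to Fried, Ghys and Christy; see~\cite[Problem~3.54]{Ki} and the account in~\cite{BST}. The conjecture bearing their names is the first line of the table.

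That conjecture was established for geodesic flows of surfaces by Fried, for suspensions by Minakawa (see~\cite{DS}), and by Tsang for flows with a Birkhoff section of Penner type and for flows on graph manifolds~\cite{Ts2,Ts3}. Barthelm\'e, Salmoiraghi and Tsang~\cite{BST} proved a version in which a second operation, bicontact padding, is also allowed. These works assume orientable foliations. Our concern is the whole classification, and especially the non-orientable and equivariant cases, where orientation data no longer determine the class.

\begin{introcoro}\label{C:C}
A transitive Anosov flow on a non-orientable closed 3-manifold is almost equivalent to a suspension if and only if one of $E^u,E^s$ is orientable and the Arf invariant is~$1$.
\end{introcoro}

When $w$ is trivial, $\Omega(G,w)=\Omega_3^{\Spin}(BG)$. For instance, flows with a free involution preserving the orientations of both bundles are classified by~$\ZZ/8$.

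Our proof relies on the horizontal Goodman surgery of Tsang~\cite{Ts1}, in a form close to the Legendrian-transverse surgery of Salmoiraghi~\cite{Sa}. Tsang proved that on an oriented manifold this operation preserves the almost equivalence class. We need that theorem without orientability and using free orbits only, so we prove it in this form. As he does, we start by making the surgery curve homotopic to a closed orbit through auxiliary surgeries. We then show that enough horizontal surgeries turn any framed 3-manifold into an Anosov flow whose class is well defined. The passage from surgery to bordism follows Cochran, Gerges and Orr~\cite{CGO}.

\subsection{Organisation of the paper}

Section~\ref{S:Prelim} fixes the vocabulary. In Section~\ref{S:Twist} we treat horizontal surgeries by means of explicit transverse annuli. Section~\ref{S:Screens} makes a flow hyperbolic when the cone condition fails only in a few flow boxes, and Section~\ref{S:Framings} produces such flows from framings. The main results are proved in Section~\ref{S:Bordism}.

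\section{Preliminaries: framings, cones and Birkhoff sections}\label{S:Prelim}

We use freely the cone criterion, structural stability, shadowing, and the $C^1$ regularity of weak bundles in dimension three~\cite{FH}. All constructions take place in $M$ or, equivariantly, in its connected cover~$\hM$.

\subsection{Framings}

A \term{framing} is a triple $F=(X,U,S)$ of pointwise independent vector fields on $\hM$ on which $G$ acts by $1,w^u,w^s$ respectively. It has a class $[F]\in\Omega(G,w)$. It is \term{divergence-free} if the three fields preserve the lift of a smooth density on~$M$.

\begin{lemma}\label{L:Inv}
Suppose that $\varphi,\varphi'$ are related by an equivariant almost equivalence respecting orientations. Then $[\varphi']-[\varphi]$ is a sum of terms indexed by the removed orbits $\gamma\subset M$ whose meridian is not preserved. The term of $\gamma$ comes from $\Omega(C,w)$, where $C\subset G$ is generated by the holonomy of~$\gamma$. In particular $\varphi\sim\varphi'$ implies $[\varphi]=[\varphi']$.
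\end{lemma}

\begin{proof}
The equivalence preserves the stable and unstable manifolds of the remaining closed orbits. By density it preserves both weak foliations. In oriented foliated charts it therefore reads $(t,u,v)\mapsto(h_1(t,u,v),h_2(u),h_3(v))$, each component being increasing in its own variable. Such germs form a convex set, so the framings of the tangent microbundles correspond up to homotopy. As $O\to TOP$ induces isomorphisms on $\pi_0,\pi_1,\pi_2$~\cite{KS}, the twisted spin structures correspond.

Hence $M'$ is obtained from $M$ by replacing tubular neighbourhoods $V$ of the removed orbits by other ones $V'$, with the structure unchanged elsewhere. The difference of the classes is the sum of the closed manifolds $V'\cup(-V)$. If the meridian is preserved, the gluing extends to $V\to V'$. The structure on $V$ is determined by its restriction to $\partial V$, so in that case we get a double, which bounds. The last assertion follows from $\Omega_3^{\Spin}=0$.
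\end{proof}

\subsection{Cone flows}

A \term{cone flow} consists of a vector field $X$ preserving a smooth density and two fields $Z_\pm$ such that $(X,Z_++Z_-,Z_+-Z_-)$ is a framing. Only the rays defined by $Z_\pm$ in $T\hM/\RR X$ matter. They span the \term{null lines}. The \term{cone} consists of their non-negative combinations and the opposites of these.

A null line is \term{monotone} at a point if the linearised flow carries it into the interior of the cone with non-zero speed. The cone flow is monotone if both lines are monotone everywhere. It is then Anosov by the cone criterion, and transitive since it preserves volume. So it is a $(G,w)$-flow.

A \term{null curve} is a curve in $\hM$ directed by $Z_+$, or by $Z_-$, modulo $X$; we use the same name for its projection. A \term{null knot} is an embedded free closed null curve in~$M$. A \term{null annulus} is an embedded annulus transverse to $X$ and foliated by null knots.

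Where a null line is monotone, it spans with $X$ a contact structure~\cite{Mi,ET}. There are then local \term{front coordinates} $(x,y,p)$ in which $X$ is a positive multiple of $\partial_p$ and null curves are the graphs $y=y(x)$, $p=y'(x)$. The cone lies on the side of slopes smaller than~$p$. A null curve can thus be deformed by deforming its front $y(x)$, and an orbit segment, run in either direction, is a limit of null arcs with sharply bent fronts.

\begin{lemma}\label{L:Model}
Every $(G,w)$-flow is orbit equivalent to a monotone flow admitting a divergence-free framing $(X,U,S)$ with the following properties: $U$ is interior to the cone, $S$ is outside it, and $U\pm S$ lies in the same open quadrant of $E^u\oplus E^s$ as $Z_\pm$.
\end{lemma}

\begin{proof}
By Asaoka's theorem~\cite{As}, the transitive flow on $M$ is orbit equivalent to a smooth Anosov flow preserving a smooth volume. By averaging along the flow, choose equivariant $C^1$ forms $\lambda^u,\lambda^s$ with kernels $\RR X\oplus E^s$ and $\RR X\oplus E^u$ such that $\mathcal L_X\lambda^u=r^u\lambda^u$ and $\mathcal L_X\lambda^s=r^s\lambda^s$, where $r^u>0>r^s$. The cone $|\lambda^s|\le|\lambda^u|$ is monotone. The vector field dual to $d\lambda^s$ through the volume lies in $\ker\lambda^s$, by integrability. It is not tangent to $X$, since $i_Xd\lambda^s\ne0$ (compare~\cite{Ho}). The same holds for $\lambda^u$. Replace both forms by smooth $C^1$-close ones vanishing on $X$, and take for $U,S$ the fields dual to $\pm d\lambda^s,\pm d\lambda^u$.
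\end{proof}

\subsection{Twists}\label{S:Twists}

On a null annulus $A$, take coordinates $(\theta,r)\in\RR/\ZZ\times I$ in which the null knots are the circles $r=\mathrm{const}$ and the transverse area is $|d\theta\,dr|$. Choose the sign of $r$ so that the cone is spanned by $\partial_\theta$ and $\partial_r+b(\theta,r)\partial_\theta$.

Fix a smooth function $\tau_0$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$, with $\tau_0'$ bounded below by a positive multiple of $\min(\tau_0,1-\tau_0)\ge0$. An \term{elementary twist} cuts $M$ along $A$ and reglues by
\[(\theta,r)\mapsto(\theta+\tau(r),r),\qquad \tau(r)=\tau_0\big((r-r_0)/\eps\big).\]
We take $\eps$ so small that $\tau'(r)\ge|b(\theta+\tau(r),r)-b(\theta,r)|$. The gluing then preserves area and maps the cone into itself. In front coordinates:
\begin{equation}\label{E:Sign}
\text{the twist advances in the direction of $x$, by an amount going from $0$ to $1$ as $y$ decreases.}
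\end{equation}

If the flow $\psi$ is monotone, the cone of the new flow widens along orbits, with a jump in the same sense at~$A$. Smoothing the slopes along orbits near the support of the twist gives a monotone flow. The null line tangent to the circles has no jump, so it moves arbitrarily little.

We denote the result by $\psi(c)$, where $c$ is a circle of~$A$. Germs of null annuli along $c$ correspond to foliations by circles near its front, so they exist and form a connected set. By structural stability, $\psi(c)$ depends only on the isotopy class of $c$ among null knots. As in Lemma~\ref{L:Inv}, twisting does not change the bordism class.

\subsection{Birkhoff sections}

The blow-up of $M$ along closed orbits replaces them by their normal circle bundles, and the flow extends to it. We use Fried's theorem in the following form.

\begin{theorem}[\cite{Fr}]\label{T:Fried}
For every $(G,w)$-flow there is a finite union $B$ of closed orbits, avoiding any given finite set of closed orbits, and a closed 1-form $\alpha$ with rational periods on the blow-up along $B$, such that $\alpha(X)>0$. For any such pair with $B\neq\emptyset$, the first-return map on the interior of a fibre of $\alpha$, lifted to $\hM$, is conjugate to a pseudo-Anosov map of a punctured surface.
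\end{theorem}

It is enough to apply Fried's construction on the oriented manifold $\hM$ and to sum the translates of the form. The avoidance holds because the boundary orbits in his construction can be taken with arbitrarily long periods.

\section{Transverse annuli and the effect of a twist}\label{S:Twist}

\begin{prop}\label{P:Twist}
If $\psi$ is monotone and $c$ is a null knot, then $\psi(c)\sim\psi$.
\end{prop}

\subsection{The case of a knot parallel to a closed orbit}

\begin{lemma}\label{L:Annulus}
Let $\psi$ be monotone and let $(B,\alpha)$ be as in Theorem~\ref{T:Fried}. Let $A_j$ be finitely many disjoint null annuli, and $\delta_j$ distinct free closed orbits outside~$B$. Suppose that the blow-up $W$ along $B\cup\bigcup\delta_j$ contains disjoint annuli $\Pi_j$, transverse to the flow, avoiding $B$ and some horseshoe, such that:
\begin{enumerate}[(i)]
\item after an isotopy along orbits, $A_j$ is a collar of one boundary circle of $\Pi_j$, and the other boundary circle lies over $\delta_j$;
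\item the circles of $A_j$ extend to a foliation of $\Pi_j$ by oriented circles on which $\alpha\ge0$;
\item for this orientation, the twist advances by an amount going from $0$ to $1$ as one crosses $A_j$ towards $\delta_j$.
\end{enumerate}
Then the flow $\psi'$ obtained by one elementary twist on each $A_j$ satisfies $\psi'\sim\psi$.
\end{lemma}

\begin{proof}
Add to $B$ two closed orbits of the horseshoe joined by a very short arc $\kappa$ directed inside the positive half of the cone. The two cone flows agree near~$\kappa$.

Normalise $X$ on $W$ so that $\alpha(X)=1$; then $\alpha$ is flow-invariant. Extend the twisting function $\tau$ by $1$ to the rest of $\Pi_j$. On a thin flow box $\Pi_j\times[0,\eps]$ set $X'=X+\beta(t)\tau\partial_\theta$, where $\beta\ge0$ is a bump function of integral~$1$. The holonomy of $X'$ across this box is the twist. So $(W,X')$ is the blow-up of $\psi'$, with unchanged meridians along~$B$. By (ii) and (iii), $\alpha(X')>0$.

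On a fibre of $\alpha$, lifted to the $G$-cover, the return maps of $X$ and $X'$ are therefore isotopic, and both are pseudo-Anosov. They are conjugate by a unique homeomorphism isotopic to the identity~\cite[Expos\'e~12]{FLP}. By uniqueness it commutes with~$G$. Its suspension is an equivariant orbit equivalence $h$ of the interiors, properly homotopic to the identity. In particular $h$ preserves the meridians of $B$ and the ambient orientation.

It remains to see that $h$ respects the orientation of $E^u$. On the universal cover, the transverse measures of the two stable foliations integrate to functions $D,D'$, increasing along $E^u$ and having a limit at each lifted puncture. A lift of $h$ fixes every lifted puncture and satisfies $D'\circ h=aD+b$ for constants $a,b$. Both functions increase along $\kappa$, so $a>0$.
\end{proof}

\subsection{Proof of Proposition~\ref{P:Twist}}

Fix $(B,\alpha)$ for $\psi$, and a large number $T$ depending only on the cone flow.

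\subsubsection{Choice of the knot}

A \term{chord} is an orbit segment with both ends on~$c$. By monotonicity, chords correspond to transverse crossings of fronts, so finitely many have duration at most~$T$. We remove them as follows.

After a generic perturbation, no orbit segment meets $c$ three times. Consider a short chord from $z$ to~$z'$. In front coordinates along the backward orbit of $z$, bend the front on a tiny interval so that it passes through the same point with the slope of $\psi^{-T-1}(z)$. Elsewhere the slope needs to increase only arbitrarily little. Linear interpolation of fronts is an isotopy of null knots. The modified arc stays near the orbit of $z$, which meets $c$ only at $z$ and~$z'$. It still crosses the front through $z'$ exactly once, and the corresponding chord now lasts more than~$T$. No other short chord appears.

So we may assume that all chords last more than~$T$. After another perturbation, $c$ misses $B$, as well as the projections of a closed orbit of $\hM$ and of one of its homoclinic orbits. It then misses the projection of a transitive horseshoe $\Lambda\subset\hM$.

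Let $A$ be a thin null annulus around $c$, missing $B$ and the projection of $\Lambda$, with return time greater than~$T$. Choose $C^1$ coordinates $(u,v)$ on $A$, with $u$ constant on stable leaves, $v$ constant on unstable leaves, and both equal on $c$ to arclength for a fixed metric on $TM/\RR X$. Unit null vectors have stable and unstable components bounded above and below. Hence returns to $A$ expand $u$ and contract $v$ by factors that tend to infinity with $T$, uniformly in~$c$. Write $A(\eta)=\{|u-v|\le\eta\}$.

\subsubsection{Choice of the closed orbits}

\begin{lemma}\label{L:Avoid}
For all small $\eta$ and every $z\in c$, there is a point $a\in A$, within $\eta/100$ of $z$ in each coordinate, whose orbit is closed, free, and meets $A(10\eta)$ only at~$a$.
\end{lemma}

\begin{proof}
We work in $\hM$ and avoid all lifts of~$A(11\eta)$. There is a length $l_0$ such that a strong unstable arc shorter than $l_0$ passes near $c$ at most once in time $T/2$. Its points hitting $A(11\eta)$ in that time lie in one subarc of length at most $C\eta$, where $C$ is independent of $c$ and~$T$. If the arc has length at least $3C\eta$, a subarc of one third of its length therefore misses $A(11\eta)$. As $T$ is large, the image of that subarc is at least twice as long as the original arc.

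Start with the unstable interval of $A$ of $u$-length $\eta/100$ centred at~$z$. After time $T/2$ it has not returned to $A$, and its orbits cross a strong unstable arc of length at least $3C\eta$. By iterating the previous step we reach an arc $J$ of length~$l_0$.

Uncountably many points of $J$ converge to $\Lambda$, since weak stable leaves are dense. Only countably many have an orbit meeting $c$, since $c$ is transverse to the weak unstable foliation. So some forward orbit from $J$ converges to $\Lambda$ at positive distance from~$c$. By following its local stable leaf, one sees that the same holds for nearby arcs. By compactness the distance is bounded below independently of $J$, and this orbit misses $A(11\eta)$ for small~$\eta$.

We have found a value of $u$. The reversed flow gives a value of~$v$. The orbit of the point $(u,v)$ converges to $\Lambda$ in both directions and never returns to $A(10.5\eta)$. Close it up inside $\Lambda$ and apply the shadowing lemma. The resulting closed orbit of $\hM$ meets the lifts of $A(10\eta)$ only once, so its stabiliser is trivial.
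\end{proof}

Take $\eta$ so that $c$ has length $n\eta$, and choose such points $a_i=(u_i,v_i)$ near $(i\eta,i\eta)$, for $i\in\ZZ/n$. The return map near $a_i$ has the form $f_i(u,v)=(P_i(u),Q_i(v))$, with $P_i,Q_i$ increasing since the orbit is free. It extends to the rectangle $|P_i(u)-u_i|\le2\eta$, $|v-v_i|\le2\eta$. At intermediate passages through $A$ this rectangle is much smaller than $\eta$ in both directions, so $f_i$ is the first return to $A(5\eta)$ on it.

The equations $u(d_{i-1})=P_i^{-1}(u(d_i))$ and $v(d_i)=Q_i(v(d_{i-1}))$ are solved by contraction. They give points $d_i$ close to $(u_{i+1},v_i)$ with $f_i(d_{i-1})=d_i$. These lie on one closed orbit $\delta$, which is free because $c$ and the orbits of the $a_i$ are.

Choose a smooth function $h$ on $A(10\eta)$, vanishing at the $a_i$, with $dh$ within $1/10$ of $dv-du$. Its level curves have slopes between $1/2$ and~$2$. Sliding the annulus along orbits, for a time bounded independently of $T$, makes them null. Since $T$ is large, the annulus stays embedded, and $c$ is isotopic to $\{h=0\}$ through null knots. We keep the notation $A,u,v$ after this slide, and write $c_t=\{h=t\}$.

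Fix $0<t_0\ll\eta$, a thin twist along $c_{t_0}$, and a pair $(B^+,\alpha^+)$ for $\psi(c_{t_0})$ with $B^+$ avoiding the orbits of the~$a_i$. Then choose $s>0$ very small.

\subsubsection{Choice of the surfaces}

Near $a_i$, put $x=(h-h\circ f_i)/2$ and $y=(h+h\circ f_i)/2$. These give front coordinates along the orbit segments going from a point to its image under~$f_i$. The annulus $A$ appears twice: as the sheet $p=-1$, where $h=y+x$, and as the sheet $p=1$, where $h=y-x$. We use these coordinates in the embedded box where $|x|\le s/10$, $-3s\le y\le-s/4$, and $p$ ranges slightly beyond $[-1,1]$.

In this box $c_t$ has the two fronts $y=t\mp x$. Let $m$ be a smooth even convex function, with a strict minimum at $0$, equal to $|x|$ for $|x|\ge\nu$, where $\nu\ll s$. Resolving the crossing in every box splits $c_t$ into $n+1$ null knots:
\begin{itemize}
\item loops $\ell_{i,t}$, with front $y=t-m(x)$, made of a short arc of $c_t$ near $a_i$ and a path running backward along the flow;
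\item a knot $c'_t$, with front $y=t+m(x)$, made of the remaining arcs and $n$ paths running forward.
\end{itemize}
As $t$ varies, these knots sweep null annuli. Put $\ell_i=\ell_{i,-s}$, $\ell=\bigcup\ell_i$ and $c'=c'_{-2s}$.

We join these knots to closed orbits by triangles and flow bands, in the manner of Fried's surfaces~\cite{Fr}. Consider the arc of $\{x=0\}\subset A$ going from $a_i$ to $c_{-s}$. With its image under $f_i$ and an arc of $c_{-s}$, it bounds a small triangle in $\{h\ge-s\}$. Attach the band of orbit segments joining the arc to its image. We obtain an annulus $\Pi_i$ from the unrounded $\ell_i$ to the orbit of~$a_i$.

Next let $q_i$ be the point of $c_{-2s}$ near $a_i$ with $x=0$. Join it to $d_{i-1}$ by the arc $\gamma_i$ on which $v$ is an affine function of $P_i(u)$. That affine function has slope close to $-1$. So $dv/du<-2$ on $\gamma_i$, and $-1/2<dv/du<0$ on $f_i(\gamma_i)$. The curve $\{x=0\}$ satisfies the same bounds, so we may smooth $\gamma_i$ and make it follow $\{x=0\}$ near~$q_i$.

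The arcs $f_i(\gamma_i)$ and $\gamma_{i+1}$ meet at $d_i$, and with an arc of $c_{-2s}$ they bound a triangle in $\{h\le-2s\}$. On this triangle $u+v$ ranges between its values at $f_i(q_i)$ and $q_{i+1}$, so these $n$ triangles are disjoint. Joining each $\gamma_i$ to $f_i(\gamma_i)$ by a flow band gives an annulus $\Pi_0$ from the unrounded $c'$ to~$\delta$.

All $2n$ triangles are disjoint and lie in $A(5\eta)$, and all bands consist of first-return segments to $A(5\eta)$. Hence $\Pi_0,\dots,\Pi_n$ are disjoint and embedded in the blow-up. Every orbit meeting them meets $A$, so they avoid $B$ and the projection of~$\Lambda$.

Seen along the flow, the triangles at the two ends of a band lie on opposite sides of it. So the band can be tilted into a steep monotone graph, transverse to the flow. Near $\ell_i$ and $c'$ we do this with the function $m$, so that the null annuli become collars.

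Orient the circles parallel to the boundary so that they run forward along the bands. Before the slide, the triangles had diameter $O(\eta)$. An isotopy along orbits therefore puts each triangle in a leaf of $\alpha$, and makes a local primitive of $\alpha$ increase across each tilted band. This is condition (ii) of Lemma~\ref{L:Annulus}.

Condition (iii) follows from~\eqref{E:Sign}. Indeed $c'$ is oriented by increasing $x$ and $\delta$ lies on the side of decreasing $y$, while for $\ell_i$ both signs are reversed. The lemma gives
\begin{equation}\label{E:One}
\psi(\ell\cup c')\sim\psi.
\end{equation}
As $s$ is small, $\Pi_1,\dots,\Pi_n$ also avoid $B^+$ and the twist along $c_{t_0}$. The same argument with $\alpha^+$ gives
\begin{equation}\label{E:Two}
\psi(\ell\cup c_{t_0})\sim\psi(c_{t_0})\sim\psi(c).
\end{equation}

\subsubsection{Sliding the knot}

By \eqref{E:One} and~\eqref{E:Two}, it suffices to show that $c_{t_0}$ and $c'$ are isotopic null knots of $\psi(\ell)$. We take the twists along $\ell$ supported on the $\ell_{i,t}$ with $t$ very close to~$-s$. First move $c_{t_0}$ to $c_{-s/2}$ through the $c_t$; these miss the supports.

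For $-2s\le t\le-s/2$, define a curve $k_t$ that follows $c_t$ between consecutive boxes and behaves as follows at the $i$th one.
\begin{itemize}
\item It enters along a front $y=t-m(x)+j_-(x)$. Here $j_-=2|x|$ near the left side, and $j_-'<0$ until $j_-$ vanishes to infinite order at a point $x=e$ near~$0$.
\item It undergoes the twist, if any, and follows $\ell_{i,t}$ in the direction of $x$ until it next reaches $x=0$.
\item It leaves along $y=t-m(x)+j_+(x)$. Here $j_+$ vanishes to infinite order at $0$, $j_+'>0$ for $x>0$, and $j_+=2x$ near the right side.
\end{itemize}
Since $\nu\ll s$, the slopes can be kept within the box. Let $\tau\in[0,1]$ be the amount of the twist on $\ell_{i,t}$. By~\eqref{E:Sign} it goes from $0$ to $1$ as $t$ decreases. Set $e=e_0(1-2\tau)$, with $0<e_0\ll\nu$.

The middle portion then makes strictly between zero and one turn. The first portion lies in $\{p<-m'(x)\}$, before the annulus swept by the $\ell_{i,t}$, and the last portion lies after it. So $(k_t)$ is a smooth family of embedded null knots in the twisted manifold.

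For $t=-s/2$ the curve has two fronts in each box. They lie on or above that of $\ell_{i,t}$, and their difference has positive derivative. The same is true of $c_t$, so linear interpolation is an isotopy from $k_t$ to $c_t$ that misses the twists.

For $t=-2s$ it has a single front in each box, which we interpolate linearly with $t+m(x)$. An intermediate curve meets $\{p=-m'(x)\}$ only where $-e_0\le x\le0$. There $y+m(x)\le-2s+2\nu$, so the twists are missed again.

Finally, once the cone of $\psi(\ell)$ is smoothed, an arbitrarily small slide along orbits makes this whole family null again. This proves Proposition~\ref{P:Twist}.\qed

\section{Screens}\label{S:Screens}

Strong shears can restore a cone condition, as is familiar from linked twist maps and billiards (see~\cite{Wo}). The point of this section is that the resulting class does not depend on where we shear.

A \term{box} of a cone flow is a flow box $D\times[0,1]$, with coordinates $(x,y)$ on $D$, in which $\partial_x$ is interior to the cone and $\partial_y$ is outside it. One of the null lines, called \term{good}, is required to be monotone throughout the box. Given some boxes, a null curve is \term{allowed} if it follows the good line whenever it meets one of them.

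\begin{definition}
A \term{boxed flow} is a cone flow with finitely many disjoint boxes such that:
\begin{enumerate}[(B1)]
\item both null lines are monotone outside the interiors of the boxes;
\item from any interior point of a lifted box to any other there is an allowed null curve in~$\hM$.
\end{enumerate}
An orbit segment $\{z\}\times[0,1]$ of a box is \term{critical} if monotonicity fails somewhere on it. A \term{screen} is a finite family of disjoint null annuli with allowed circles, whose interiors meet the interior of every critical segment.
\end{definition}

\begin{lemma}\label{L:Screen}
Suitable twists along a screen produce a monotone flow. Its class modulo $\sim$ depends only on the screen. This class is unchanged if one passes to a screen contained in the given one, or slightly perturbs the boxed flow and the screen.
\end{lemma}

\begin{proof}
In a box, let $\beta>0$ be the absolute slope of the null line that is not good. Monotonicity means $X\beta>0$. Over a small open set of $D$ covered by a sheet of the screen, one can replace $\beta$ by a positive function that agrees with it near both ends of the box and has positive derivative, except for a jump on that sheet. Glue these functions by a partition of unity on $D$, using $\beta$ itself away from the critical segments. We get a cone field that is monotone off the screen and has the same good lines. It jumps only on a compact subset of the interior of the screen.

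With the notation of Section~\ref{S:Twists}, let $b^-,b^+$ describe this cone on the two sides of the screen. Call a product of elementary twists \emph{admissible} if all factors are thin enough for $b^\pm$, and the total shear satisfies $\tau'>\sup|b^-|+\sup|b^+|$ on the circles meeting the jump set. Such products exist. They map the cone into itself, so they give monotone flows.

One can add a factor to an admissible product by inserting it near the boundary of an annulus, and then sliding it into place. By Proposition~\ref{P:Twist} and structural stability, the class does not change. Two admissible products can therefore be compared through their product. Moreover, any two choices of the modified cone field have a common admissible product. This proves independence.

A modified cone field and an admissible product for a smaller screen also serve for a larger one. The last assertion is structural stability.
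\end{proof}

Two screens usually intersect, so we single out a family of screens that can be compared.

\begin{lemma}\label{L:Canonical}
Every boxed flow has screens, and determines a class of $(G,w)$-flows which is the class of some of them. This class is constant along paths of boxed flows. Adding or deleting a box without critical segments does not change it, provided \textup{(B2)} holds before and after.
\end{lemma}

\begin{proof}
A \emph{thread} consists of an allowed free closed null curve, a contact chart identifying it with the zero section of $J^1(S^1)$, and a function $\beta\ge0$ on $S^1$ that is positive on one open interval. The chart may be an immersion. We ask that the 1-jets of the functions $t\beta$, $|t|\le1$, be allowed null curves. Over the interval they sweep a surface whose closure is the \emph{eye} of the thread; it must be embedded in the interior of a box.

A \emph{system} is a finite family of threads with disjoint eyes, such that every critical segment meets the interiors of three different eyes.

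\emph{Systems exist, with eyes avoiding finitely many given eyes.} The critical segments form a compact set. So they all meet the interiors of finitely many disjoint small transverse discs, which lie inside the boxes and avoid the given eyes. Near each disc take front coordinates for the good line in which the disc is $\{p=0\}$.

Let $\omega$ be a smooth periodic function with range $[-\frac12,\frac12]$. The curves $y=\eps^2(j+(-1)^j\omega(x/\eps))$, $j\in\ZZ$, tile the plane by fronts of small eyes whose slopes are $O(\eps)$. Shear this tiling by five distinct small slopes, take $\eps$ much smaller than their differences, and translate generically. No point then lies on the edges of three tilings. Shrink the tiles slightly. They lift to disjoint eyes covering each point at least three times, and we keep those that are needed. By (B2), the axis of each eye extends to an allowed free closed null curve, and the Legendrian neighbourhood theorem extends the chart.

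\emph{A generic system gives screens.} Perturb the closed curves outside their own eyes. They become embedded and disjoint, and, apart from their own axes, they meet the eyes transversely at finitely many interior points. Call the leaves of the eyes through these points \emph{pierced}. Within a box, leaves of different eyes have transverse fronts, because the eyes are disjoint. Each pierced leaf can be moved independently. So generically no critical segment meets pierced leaves of three different eyes.

Remove small intervals around the parameters $t$ of the pierced leaves. For the remaining parameters and small $\eps>0$, the 1-jets of $t(\beta+\eps)$ sweep disjoint null annuli. By compactness they form a screen. By Lemma~\ref{L:Screen}, its class is independent of the small intervals and of $\eps$, and does not change on passing to a subsystem or perturbing the system.

Given two generic systems, choose a third whose eyes avoid those of both. After a perturbation, its union with either one is a generic system. So all three give the same class.

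Under a small deformation of the boxed flow, Gray's stability theorem carries a generic system and its screens along, so the class is locally constant. Finally, a system with no eye in a box without critical segments remains a system when that box is deleted.
\end{proof}

\section{From framings to flows}\label{S:Framings}

\begin{prop}\label{P:Phi}
Every framing $F$ determines a class $\Phi(F)$ of $(G,w)$-flows modulo $\sim$, which depends only on the homotopy class of $F$ and has bordism class $[F]$. If $F$ comes from the Anosov splitting of a $(G,w)$-flow $\varphi$, put in the form of Lemma~\ref{L:Model}, then $\Phi(F)$ is the class of~$\varphi$.
\end{prop}

\subsection{Choice of the framing}

The next lemma is Gromov's theorem on divergence-free frames~\cite{Gr}, with twisted coefficients.

\begin{lemma}\label{L:Gromov}
Every framing is homotopic to a divergence-free one. The homotopy can be fixed near a free knot along which the framing is already divergence-free. Homotopic divergence-free framings are homotopic through divergence-free framings.
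\end{lemma}

\begin{proof}
We look for three pointwise independent closed 2-forms $\omega_i+d\lambda_i$ with values in flat line bundles. In the first two statements $\omega_i=0$; note that closed 2-forms are exact near a knot. In the third, the $\omega_i$ interpolate linearly between the given ends.

This is an open relation on the 1-jet of $(\lambda_1,\lambda_2,\lambda_3)$. In the principal direction of a covector $\xi$, each of the three dual vectors $V_i$ varies freely by elements of $\ker\xi$. If all $\xi(V_i)$ vanish, the relation is empty in that principal subspace. Otherwise, after a linear change, it asks that two free vectors of the plane $\ker\xi$ be independent. Each component of $GL_2(\RR)$ has all matrices as its convex hull. So the relation is ample, and the parametric and relative $h$-principle for open ample relations applies~\cite[Chapter~18]{EM}.
\end{proof}

\subsection{Choice of the cone field}

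Let $F=(X,U,S)$ be divergence-free and put $Y_\pm=U\pm S$. We consider cones with $Z_\pm=U\pm e^{\sigma_\pm}S$. The equivariant pair $\sigma_\pm$ is a single function $\sigma$ on the double cover of $M$ formed by the null lines. Monotonicity is an inequality $X\sigma>\rho(z,\sigma)$, with $\rho$ continuous.

We allow $\sigma$ to jump along finitely many small transverse discs of this double cover, whose images in $M$ are embedded and disjoint. The jump vanishes near the boundary of each disc, and $\sigma$ extends smoothly from both sides.

\begin{definition}
Such a function $\sigma$ is \term{adapted} to $F$ if it is monotone everywhere, including on both sides of the discs, and if the following holds for each $z\in\hM$ and each sign. Modulo $X$, the vector $Y_\pm(z)$ is a positive combination of two independent vectors, each obtained by transporting $Z_\pm$ along the flow from a point outside the discs. We call these two points \term{witnesses} for~$z$.
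\end{definition}

By compactness this is an open condition. In the situation of Lemma~\ref{L:Model} the monotone cone is adapted, with no discs, since the transported null lines sweep whole open quadrants.

\begin{lemma}\label{L:Teeth}
Adapted functions exist, with discs avoiding finitely many given transverse discs. Any two are joined by a path of adapted functions, along which discs with zero jump may be added or deleted.
\end{lemma}

\begin{proof}
For every $\eps>0$ there is a finite family of disjoint small transverse discs, avoiding the given ones, whose interiors meet every orbit segment of duration~$\eps$. To get it, cut any such covering family into small overlapping pieces and shift them along the flow. We take two parallel copies of each disc, one for each null line.

Let $\sigma^0,\sigma^1$ be given, with disjoint discs; for the existence statement take both to be zero. Let $R>2+\sup|\sigma^i|$. Choose $N$ so large that adding a function bounded by $R+1$, with derivative at least $N$ along $X$, makes every convex combination of $\sigma^0,\sigma^1$ monotone.

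Take a family of discs $D_j$ as above, and a partition of unity $(\chi_j)$ subordinate to the flow boxes $D_j\times(-\eps,\eps)$. Let $\zeta$ be the sum of the functions equal to $N\int_{-\eps}^t\chi_j$ for $t<0$ and to $-N\int_t^\eps\chi_j$ for $t>0$. Then $X\zeta=N$ off the discs, and $\zeta=O(N\eps)$.

Take a second family. In a very thin flow box around each of its discs, consider a function of $t$ that rises from $0$ to $R$, jumps to $-R$, and rises back to $0$, with short plateaus at $\pm R$. Cut it off near the boundary of the disc, and let $\zeta'$ be the sum. Then $X\zeta'\ge0$, and $\zeta'$ takes both values $\pm R$ on every orbit segment of duration~$2\eps$.

For $\eps$ small, $(1-t)\sigma^0+t\sigma^1+\zeta+\zeta'$ is monotone. It is adapted, because near each point of an orbit it takes a value above $1$ and a value below~$-1$. This proves existence.

If $\sigma^i$ is adapted, so is $\sigma^i+t\zeta$ for $t\in[0,1]$, since $\zeta$ is small and $X\zeta>0$. So is $\sigma^i+\zeta+t\zeta'$: witnesses can be moved within orbit intervals of uniform length, hence off the thin support of~$\zeta'$. This joins $\sigma^0$ to~$\sigma^1$. If their discs meet, pass through a third adapted function.
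\end{proof}

\subsection{Connecting points by null curves}

Fix an adapted $\sigma$ and a sign. A \term{chain} is a path in $\hM$ made of orbit segments, run in either direction, and of null arcs of that sign avoiding the discs where that null line jumps.

\begin{lemma}\label{L:Chain}
There is a chain from any point of $\hM$ to any other.
\end{lemma}

\begin{proof}
Let $E$ be the set of points reached from a given one. It is a union of orbits. On a transversal at any point $z$, the two witnesses give two independent vector fields whose forward flows preserve~$E$. If $z\in\overline E$, the local open quadrant that they span at $z$ is therefore contained in~$E$. The vector $Y_\pm(z)$ points into this quadrant. So the time-one map $g$ of $Y_\pm$ sends $\overline E$ into $\operatorname{int}E$. As $g$ preserves volume, the open set $\operatorname{int}E\setminus g(\overline E)$ has measure zero and is empty. Thus $\operatorname{int}E$ is non-empty, open and closed.
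\end{proof}

We now smooth the jumps while leaving passages for null curves. Take each disc to be a rectangle in coordinates $(x,y)$ whose axes are directed by $U,S$ modulo $X$, and let $t$ be the flow coordinate. Let $\beta^-,\beta^+$ be smooth extensions of the slopes of the jumping line on the two sides. Fix a smooth periodic function $\chi:\RR\to[0,1]$ that equals $0$ on one interval and $1$ on another. Replace the slope by $(1-k)\beta^-+k\beta^+$, where
\[k=\chi(x/\eps)\,k_1(t)+\big(1-\chi(x/\eps)\big)\,k_2(t),\]
and $k_1,k_2$ rise from $0$ to $1$ inside $(-2\eps,-\eps)$ and $(\eps,2\eps)$ respectively.

Monotonicity is a convex condition in these coordinates. It can therefore fail only in two layers of boxes, lying over strips parallel to the $y$-axis. Each layer has a gap in every period of $\chi(x/\eps)$. The null line that did not jump is the good line of these boxes.

\begin{lemma}\label{L:Blinds}
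For small $\eps$ this is a boxed flow. The bound on $\eps$ is uniform over compact families of pairs $(F,\sigma)$.
\end{lemma}

\begin{proof}
We must check (B2). Take two points of a lifted disc and join them by a chain for the good line of that disc. We may assume that the chain begins and ends with null arcs, and that arcs and orbit segments alternate.

Suppose that one of its orbit segments crosses a disc where this line jumps. Just before the first layer, follow a null arc in a level $t=\mathrm{const}$ until $x$ is in a gap. Pass through the gap along the flow. Do the same at the level $t=0$ for the second layer. Slopes are bounded, so the total displacement is $O(\eps)$.

The modified path stays where the line is monotone. So its orbit segments can be replaced by null arcs with an arbitrarily small further error. A small change in the front of the next arc of the chain absorbs the error, and we obtain an allowed null curve with the right endpoints. The same chain serves for nearby endpoints and nearby $(F,\sigma)$, and compactness concludes.
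\end{proof}

\subsection{Proof of Proposition~\ref{P:Phi}}

Make $F$ divergence-free, choose an adapted $\sigma$, and let $\Phi(F)$ be the class attached by Lemma~\ref{L:Canonical} to the boxed flow of Lemma~\ref{L:Blinds}. As $\eps$ varies, the boxes move continuously, except that strips appear or disappear near the sides of the discs, where nothing is critical. So the class is independent of small~$\eps$.

By Lemma~\ref{L:Teeth}, it is independent of $\sigma$, and hence of the auxiliary choices made at its discs. Adaptedness is open, and the coordinates on the discs can follow a small change of~$F$. So the class is locally constant in $F$, and Lemma~\ref{L:Gromov} gives homotopy invariance.

The flow is obtained by twists along free annuli, so its bordism class is~$[F]$. For the framing of Lemma~\ref{L:Model}, no disc and no twist is needed.\qed

\section{Bordism and the classification}\label{S:Bordism}

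\subsection{Surgery on framings}

Let $K\subset M$ be a free knot. Suppose that near $K=\{r=t=0\}$ the framing has the form
\begin{equation}\label{E:Model}
X=\partial_t,\qquad\{Y_+,Y_-\}=\{\partial_\theta-t\partial_r,\ \partial_r-t\partial_\theta\},
\end{equation}
in either order. This model is divergence-free, $\sigma=0$ is monotone in it, and $\{t=0\}$ is a null annulus. Perform a thin elementary twist there.

In the coordinates continued backward from $t>0$, the old framing on $t<0$ is the image of~\eqref{E:Model} under the shear $\partial_r\mapsto\partial_r+\tau'(r)\partial_\theta$. Replace $\tau'$ by $\chi(t)\tau'$, where $\chi$ decreases from $1$ to $0$ on $[-2\eps,-\eps]$ with $\chi'=O(1/\eps)$. We get a framing $F'$ of the surgered manifold. It is still divergence-free, since only the coefficients of $\partial_\theta$ change and they do not depend on~$\theta$. Moreover $\sigma=0$ is still monotone for small $\eps$: the new term has the favourable sign for one null line, and is $O(t^2\chi'\tau')=O(\eps)$ for the other.

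\begin{lemma}\label{L:Surgery}
One has $\Phi(F')=\Phi(F)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{L:Gromov} we may assume $F$ divergence-free. Choose nested neighbourhoods $V_0\Subset V_1\Subset V_2$ of $K$ in the model. In the proof of Lemma~\ref{L:Teeth}, let the $\chi_j$ sum to $1$ only outside $V_1$, with flow boxes avoiding~$V_0$. Place the discs of $\zeta'$ outside $V_1$, so that they provide witnesses for the points outside~$V_2$. On $V_2$ the model provides witnesses at small times, since $\zeta$ is small and $\zeta'$ has thin support. So $\sigma=\zeta+\zeta'$ is adapted to $F$ and vanishes on~$V_0$. If the surgery takes place close enough to $K$, it is also adapted to $F'$, because points of $V_0$ have arbitrarily close witnesses.

The finitely many chains used in Lemma~\ref{L:Blinds} can be perturbed to miss~$K$. For all small $\eps$, condition (B2) is then met by curves avoiding a fixed neighbourhood of $K$, in which we perform the surgery. One system of threads, and one screen, thus serve for both framings. The two resulting monotone flows differ by an elementary twist along $K$, and Proposition~\ref{P:Twist} applies.
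\end{proof}

Call \term{spin surgery} the effect of attaching a 2-handle along a free knot $K$ in such a way that the twisted spin structure extends over the handle. Every spin surgery is of the above form, for either order in~\eqref{E:Model}. Indeed, let $\lambda$ be the attaching longitude and $\mu$ the meridian. The extension condition says that $F|_K$ is not homotopic to the frame given by the tangent of $K$ and~$\lambda$. So it is homotopic to the frames given by the tangent and $\lambda\pm\mu$. The two orders in~\eqref{E:Model} give twists of opposite signs. Performed with these two longitudes respectively, they both produce the slope~$\lambda$.

\begin{lemma}\label{L:Local}
The class $\Phi(F)$ depends only on the twisted spin structure of~$F$.
\end{lemma}

\begin{proof}
Up to homotopy, framings with the same spin structure differ inside a ball, by an element of $\pi_3(SO(3))=\ZZ$. In another ball, take a $0$-framed unknot and realise this spin surgery in the two ways above. We get framings $F',F''$ of the same manifold, with the same spin structure.

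Compute the relative Pontryagin number of the trace of the surgery over that ball. The trace of a twist is the Lefschetz singularity $(z_1,z_2)\mapsto z_1z_2$. The boundary framings, completed by the normal vector, extend over the complement of the critical point by the fields $(z_1,-z_2)$, $(\bar z_2,\bar z_1)$ and their multiples by~$i$. This frame represents a generator of $\pi_3(SU(2))$, so the Pontryagin number is~$\pm2$.

The two orders in~\eqref{E:Model} give this model opposite orientations, so the two numbers differ by~$4$. That is the effect of a generator of $\pi_3(SO(3))$~\cite{KM}. Hence, if $F^+$ is obtained from $F$ by inserting the appropriate generator, $(F^+)'$ is homotopic to~$F''$. Lemma~\ref{L:Surgery} gives $\Phi(F^+)=\Phi(F'')=\Phi(F)$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:B}}

The map is well defined by Lemma~\ref{L:Inv}. By attaching 1-handles, represent a given bordism class by a manifold whose $G$-cover is connected. Its twisted spin structure gives a framing over the 2-skeleton, which extends because $\pi_2(SO(3))=0$. Proposition~\ref{P:Phi} now gives surjectivity.

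Suppose that $[\varphi]=[\varphi']$, with both flows as in Lemma~\ref{L:Model}. Take a connected bordism from $M$ to $M'$ without 0- or 4-handles. Since $\pi_1(M)\to G$ is onto, the core of each 1-handle closes up in $M$ to a circle with trivial holonomy. Surgery on this circle, with the framing compatible with the spin structure, replaces the 1-handle by a 2-handle. The 3-handles are treated in the same way from~$M'$.

Thus $M'$ is obtained from $M$ by spin surgeries. The structure on a surgered manifold is determined by its restriction to the complement of the surgery. By Lemmas~\ref{L:Surgery} and~\ref{L:Local}, $\Phi$ takes the same value on the framings of $\varphi$ and~$\varphi'$. By Proposition~\ref{P:Phi}, $\varphi\sim\varphi'$.\qed

\subsection{Computation of the bordism groups}

For a subgroup $H\subset\{\pm1\}^2$, write $\Omega(H)$ for the group associated with the inclusion.

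\begin{lemma}\label{L:Groups}
The group $\Omega(H)$ vanishes if $H$ is trivial or diagonal. In the three other cases it is $\ZZ/2$, detected by the Arf invariant or the parity.
\end{lemma}

\begin{proof}
The trivial group gives $\Omega_3^{\Spin}=0$. If $H$ is one of the two factors, the structure is a $\mathrm{Pin}^+$ structure, and $\Omega_3^{\mathrm{Pin}^+}=\ZZ/2$~\cite{KT}. The Arf invariant is a homomorphism on this group. It is non-zero on the suspension of a hyperbolic matrix of determinant $-1$, where the surface is a fibre torus with its translation-invariant framing.

In the remaining cases we use the Atiyah--Hirzebruch spectral sequence of the Thom spectrum of $-L^u-L^s$. In total degree three its terms are
\[E^2_{3,0}=H_3(H;\ZZ^{w^uw^s}),\qquad E^2_{2,1}=H_2(H;\ZZ/2),\qquad E^2_{1,2}=H_1(H;\ZZ/2).\]
The differentials $d_2$ leaving the rows $0$ and $1$ are dual to $\Sq^2$, after reduction mod~$2$ for the row~$0$~\cite{Te}. The cohomology of the Thom spectrum is spanned by Laurent monomials in the classes $w_1$ of the line bundles, with the usual Steenrod action.

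If $H$ is diagonal, the generator in degree $p$ is $a^{p-2}$. The identity $\Sq^2a^{-2}=1$ kills $E_{2,1}$, and $\Sq^2a^{-1}=a$ kills both $E_{3,0}$ and $E_{1,2}$.

If $H=\{\pm1\}^2$, a basis in degree $p$ consists of the $a^ib^j$ with $i,j\ge-1$ and $i+j=p-2$. The twisted integral homology has exponent two, so it is dual to cohomology modulo the image of $\Sq^1$. That image is spanned by $b+a^{-1}b^2$ and $a+a^2b^{-1}$ in degree three, and by $a^2$ and $b^2$ in degree four. The identities $\Sq^2a^{-1}=a$ and $\Sq^2b^{-1}=b$ therefore kill $E_{3,0}$ and $E_{1,2}$. Moreover
\begin{gather*}
\Sq^2(a^{-1}b)=ab+b^2,\qquad \Sq^21=0,\qquad \Sq^2(ab^{-1})=ab+a^2,\\
\Sq^2(a^{-1}b^{-1})=a^{-1}b+1+ab^{-1}.
\end{gather*}
So the dual of $E^3_{2,1}$ is the span of $1$ and $a^{-1}b+ab^{-1}$, modulo their sum. This is $\ZZ/2$, and no later differential affects it. The parity is induced by a map to the sphere spectrum which pulls the fundamental class back to the monomial~$1$. By naturality it is non-zero on $E^\infty_{2,1}$.
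\end{proof}

\subsection{Proof of Theorem~\ref{T:A} and Corollary~\ref{C:C}}

A flow of type $H$ lifts to the cover on which $E^u,E^s$ are orientable. A choice of orientations makes it an $(H,w)$-flow, where $w$ is the inclusion. Changing the orientations acts on $\Omega(H)$ by automorphisms, hence trivially. Conversely, every $(H,w)$-flow descends to a flow of type~$H$. By Theorem~\ref{T:B}, every element of $\Omega(H)$ occurs, and flows with the same type and the same class are almost equivalent.

It remains to see that an arbitrary almost equivalence preserves the class. It lifts to the covers, and we choose the orientations to match. The neighbourhood of an orientation-reversing orbit is a solid Klein bottle. Its meridian is preserved, being the only non-separating two-sided simple curve on the boundary up to isotopy. Any other orbit has trivial or diagonal holonomy, so its term in Lemma~\ref{L:Inv} vanishes by Lemma~\ref{L:Groups}. The classes of type $H$ are therefore in bijection with $\Omega(H)$, and there are $1+1+2+2+2=8$ in all.

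Finally, a suspension on a non-orientable manifold comes from a matrix of determinant~$-1$. Exactly one eigenvalue is negative, and it can be either one. The Arf invariant is $1$, as seen in the proof of Lemma~\ref{L:Groups}. Corollary~\ref{C:C} follows.\qed

\begin{thebibliography}{CGO}

\bibitem[As]{As} M. Asaoka, \emph{On invariant volumes of codimension-one Anosov flows and the Verjovsky conjecture}, Invent. Math. 174 (2008).

\bibitem[BST]{BST} T. Barthelm\'e, F. Salmoiraghi, C. C. Tsang, \emph{There is only one transitive Anosov flow (in dimension 3, with orientable foliations, up to bicontact padding and Goodman surgeries)}, arXiv:2611.00977.

\bibitem[CGO]{CGO} T. Cochran, A. Gerges, K. Orr, \emph{Dehn surgery equivalence relations on 3-manifolds}, Math. Proc. Cambridge Philos. Soc. 131 (2001).

\bibitem[DS]{DS} P. Dehornoy, M. Shannon, \emph{Almost equivalence of suspension Anosov flows}, arXiv:1910.08457.

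\bibitem[EM]{EM} Y. Eliashberg, N. Mishachev, \emph{Introduction to the $h$-principle}, Amer. Math. Soc., 2002.

\bibitem[ET]{ET} Y. Eliashberg, W. Thurston, \emph{Confoliations}, Amer. Math. Soc., 1998.

\bibitem[FLP]{FLP} A. Fathi, F. Laudenbach, V. Po\'enaru, \emph{Travaux de Thurston sur les surfaces}, Ast\'erisque 66--67 (1979).

\bibitem[FH]{FH} T. Fisher, B. Hasselblatt, \emph{Hyperbolic flows}, Eur. Math. Soc., 2019.

\bibitem[Fr]{Fr} D. Fried, \emph{Transitive Anosov flows and pseudo-Anosov maps}, Topology 22 (1983), 299--303.

\bibitem[Go]{Go} S. Goodman, \emph{Dehn surgery on Anosov flows}, Lecture Notes in Math. 1007, Springer, 1983, 300--307.

\bibitem[Gr]{Gr} M. Gromov, \emph{Partial differential relations}, Springer, 1986.

\bibitem[Ho]{Ho} S. Hozoori, \emph{On Anosovity, divergence and bi-contact surgery}, Ergodic Theory Dynam. Systems 43 (2023).

\bibitem[Ki]{Ki} R. Kirby (ed.), \emph{Problems in low-dimensional topology}, in Geometric topology (Athens, GA, 1993), Amer. Math. Soc., 1997.

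\bibitem[KM]{KM} R. Kirby, P. Melvin, \emph{Canonical framings for 3-manifolds}, Turkish J. Math. 23 (1999).

\bibitem[KS]{KS} R. Kirby, L. Siebenmann, \emph{Foundational essays on topological manifolds, smoothings, and triangulations}, Princeton Univ. Press, 1977.

\bibitem[KT]{KT} R. Kirby, L. Taylor, \emph{Pin structures on low-dimensional manifolds}, London Math. Soc. Lecture Note Ser. 151, 1990.

\bibitem[Mi]{Mi} Y. Mitsumatsu, \emph{Anosov flows and non-Stein symplectic manifolds}, Ann. Inst. Fourier 45 (1995).

\bibitem[Sa]{Sa} F. Salmoiraghi, \emph{Surgery on Anosov flows using bi-contact geometry}, 2025.

\bibitem[Te]{Te} P. Teichner, \emph{On the signature of four-manifolds with universal covering spin}, Math. Ann. 295 (1993).

\bibitem[Ts1]{Ts1} C. C. Tsang, \emph{Horizontal Goodman surgery and almost equivalence of pseudo-Anosov flows}, arXiv:2401.01847.

\bibitem[Ts2]{Ts2} C. C. Tsang, \emph{Examples of Anosov flows with genus one Birkhoff sections}, arXiv:2402.00229.

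\bibitem[Ts3]{Ts3} C. C. Tsang, \emph{From pseudo-Anosov flows on graph manifolds to totally periodic flows}, arXiv:2603.27362.

\bibitem[Wo]{Wo} M. Wojtkowski, \emph{Invariant families of cones and Lyapunov exponents}, Ergodic Theory Dynam. Systems 5 (1985).

\end{thebibliography}

\end{document}
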